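\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

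\title[Compactified Bosons and the Coulomb Gas]
{Compactified Free Bosons and Tau-Functions for the Planar Coulomb Gas with a
Disconnected Droplet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Coulomb gas at an arbitrary inverse temperature
$\beta>0$ whose droplet is regular and has several connected components. We define its
$\tau$-function as the normalized partition function with a linear source, and prove
that it is asymptotically the product of a Gaussian factor and a Riemann
theta-function. The numbers of particles in the components follow an explicit discrete
Gaussian law, and every smooth linear statistic is asymptotically the sum of a Gaussian
and an independent discrete Gaussian variable. This confirms a prediction of Lebl\'e
and Serfaty; earlier results of this kind were restricted to $\beta=2$. The proof is
based on a Ward identity for the transformation that carries one particle from one
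component to another.
\end{abstract}

\maketitle \tableofcontents

\section*{Introduction}

The energy of a system of insulated conductors is a quadratic form in their charges. In
the plane the matrix of this form, the inverse of Maxwell's capacitance matrix, also
belongs to function theory: up to a constant factor it is the period matrix of the
Schottky double of the domain between the conductors. If the charges are integers and
can be exchanged at a positive temperature, then the sum over states is a theta-series
of Riemann.

Quantum field theory gives this observation a systematic form. L.A.~Takhtajan~\cite{T}
defined the $\tau$-functions of a planar domain and of a compact Riemann surface as
partition functions of free bosons with a linear source, and obtained the correlation
functions from \emph{Ward identities}. For a planar domain everything is computed by
shifting the field by the logarithmic potential of the source. For a Riemann surface the
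field takes values in $U(1)$, and the $\tau$-function is the product of a Gaussian
\emph{fluctuation part} and an \emph{instanton part}, which is a theta-series.
In~\cite{T} the field is free by definition. Here we obtain a similar factorization
for a system of interacting particles. We prove a Ward identity for the shifts
of the field that change the instanton sector, and we deduce the factorization from it.

The system is the Coulomb gas of $N$ particles in an external potential $V$,
\begin{equation}\label{gas}
d\PP=\frac{1}{Z_N(V)}\prod_{i<l}|z_i-z_l|^{\beta}\prod_{i=1}^N
e^{-\frac{\beta}{2}NV(z_i)}\,d^2z_i .
\end{equation}
As $N\to\infty$ the particles fill a compact set $\Sigma$, the droplet, according to the
equilibrium measure $\mu$. Their fluctuations are described by the linear statistics
$\cL(\xi)=\sum_i\xi(z_i)-N\int\xi\,d\mu$. For $\beta=2$ and connected $\Sigma$,
B.~Rider and B.~Vir\'ag~\cite{RV} and Y.~Ameur, H.~Hedenmalm and N.~Makarov~\cite{AHM}
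proved that $\cL(\xi)$ is asymptotically Gaussian. The central limit theorem for all
$\beta$ was obtained by T.~Lebl\'e and S.~Serfaty~\cite{LS} and, for $\xi$ supported in
the bulk, by R.~Bauerschmidt, P.~Bourgade, M.~Nikula and H.-T.~Yau~\cite{BBNY}.

When $\Sigma$ has $p\geq2$ components, the theorem in~\cite{LS} requires $p-1$ linear
conditions on $\xi$. They exclude the simplest observable, the number of particles in a
component. On the real line the answer for general $\xi$ is the convolution of a Gaussian
and a discrete Gaussian law, as was predicted by G.~Bonnet, F.~David and
B.~Eynard~\cite{BDE} and proved by M.~Shcherbina~\cite{Sh} and by G.~Borot and
A.~Guionnet~\cite{BG}. Lebl\'e and Serfaty state in~\cite[Section 1.5]{LS} that the
same is expected in the plane. For $\beta=2$ this was established, by means of orthogonal
polynomials, by Y.~Ameur, C.~Charlier and J.~Cronvall~\cite{ACC} for radial potentials,
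and by Ameur and Cronvall~\cite{AC} for a class of ring-shaped gaps. To our knowledge no
case with $\beta\neq2$ has been treated.

In this paper we prove the prediction for every $\beta>0$ and for regular droplets of
arbitrary topology. Let $n=(n_1,\dots,n_{p-1})$ be the numbers of particles near the
first $p-1$ components and let $A$ be the capacitance matrix. We show in
Theorem~\ref{main} that, up to $o(1)$ in total variation, $n$ has the law
\begin{equation*}
\mathrm{const}\cdot\exp\Bigl\{-\frac{\beta}{2}(n-\alpha_N)\cdot A^{-1}(n-\alpha_N)\Bigr\},
\qquad n\in\ZZ^{p-1},
\end{equation*}
with an explicit center $\alpha_N$. For every test function $\xi$ the $\tau$-function
$\tau_N(\xi):=\EE\,e^{\cL(\xi)}$ satisfies
\begin{equation}\label{tau}
\tau_N(\xi)=\exp\Bigl\{\mm(\xi)+\frac{(\xi_0,\xi_0)}{2\beta}\Bigr\}\,
\frac{\theta[-\alpha_N]\bigl(\frac{c(\xi)}{2\pi\sqrt{-1}}\,\big|\,\frac{\beta}{2}\Omega\bigr)}
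{\theta[-\alpha_N]\bigl(0\,\big|\,\frac{\beta}{2}\Omega\bigr)}+o(1).
\end{equation}
Here $\mm$ and $(\,,\,)$ are the mean and the Dirichlet form of~\cite{LS}, $c(\xi)$ and
$\xi_0$ are the locally constant part of $\xi$ and its orthogonal complement, and
$\Omega=\sqrt{-1}\,A^{-1}/\pi$.

The difficulty is to compare the weights of two neighboring values of $n$ up to a factor
$1+o(1)$. On the line this ultimately rests on Selberg's integral. In the plane there is
no such formula for general $\beta$, and $\log Z_N(V)$ is known only up to an error
$N^{1-\kappa}$. We remove a particle from one component, insert it in another, and move
the other particles so as to screen both defects. The average statistical weight $Y$ of
this operation is a function of the configuration, and we prove that the operation itself
changes $Y$ by only $O(N^{-1}\log^3N)$ on average. It can therefore be repeated
$N^{1-\varepsilon}$ times with essentially the same weight. The accumulated effect is
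visible in $\log Z_N(V)$, and this gives a sharp bound for $Y$.

Several ingredients are borrowed. Measuring a chemical potential by inserting a particle
goes back to B.~Widom~\cite{W}. The use of transport maps for the planar gas, and the
bound for the variation of the energy by the energy, come from~\cite{LS}. The idea of
identifying a small term by amplifying it until the free energy detects it is used
in~\cite{LS,BBNY} for smooth deformations. Such deformations cannot change $n$. The new
point is the construction and iteration of one that does.

The paper is arranged as follows. In Section 1 we fix the assumptions, define the
quantities in~\eqref{tau}, and state the two results on the Coulomb gas that we use without
proof: the central limit theorem of~\cite{LS} and the expansion of the free
energy~\cite{BBNY,Se}. In Section 2 we introduce the action functional and estimate
bilinear forms in the charge through its current. In Section 3 we construct the transfer
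of a particle and prove two deterministic estimates for it. In Section 4 we prove the Ward
identity, Theorem~\ref{ward}, and derive Theorem~\ref{main} from it.

\section{Mathematical set-up}

\subsection{The droplet}
Fix $\beta>0$ and put $g(z)=-\log|z|$. We assume that
\begin{itemize}
\item[\textbf{V1.}] $V\in C^5(\CC,\RR)$ and $\liminf_{z\to\infty}V(z)/(2\log|z|)>1$.
\end{itemize}
The functional $\iint g(z-w)\,d\mu(z)d\mu(w)+\int V\,d\mu$ has a unique minimizer $\mu$
among probability measures. Denote the minimum by $I(V)$ and the support of $\mu$ by
$\Sigma$. The measure $\mu$ is characterized by the property that, for a suitable
constant, the function $\zeta=g*\mu+V/2-\mathrm{const}$ is non-negative and vanishes on
$\Sigma$. We assume that the droplet is regular:
\begin{itemize}
\item[\textbf{V2.}] $\{\zeta=0\}=\Sigma$, and $\Delta V>0$ on $\Sigma$.
\item[\textbf{V3.}] $\partial\Sigma$ is a finite union of disjoint $C^{2,1}$ Jordan
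curves.
\end{itemize}
These are the assumptions of~\cite{LS}, with $C^5$ in place of $C^{3,1}$. The density of
$\mu$ on $\Sigma$ is $\rho=\Delta V/4\pi$.

Let $\Sigma_1,\dots,\Sigma_p$, $p\geq2$, be the components of $\Sigma$. They may be
multiply connected and nested. Fix functions $\chi_j\in C_c^\infty(\CC)$ with disjoint
supports such that $\chi_j=1$ in a neighborhood of $\Sigma_j$, and let $n_j$ be the number
of particles in this neighborhood. The space of test functions is $\cT=C^4_c(\CC,\RR)$.
The following localization property is known~\cite{A}.

\begin{lemma}\label{loc}
For every neighborhood of $\Sigma$, the probability that some particle lies outside it is
$O(e^{-cN})$ for some $c>0$.
\end{lemma}
\begin{proof}
Given the other particles, the density of $z_1$ is proportional to $e^{\beta\phi}$, where
$\phi(z)=\sum_{l>1}\log|z-z_l|-NV(z)/2$. The function $\phi+N\zeta$ is subharmonic off
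$\Sigma$ and tends to $-\infty$ at infinity, so $\phi+N\zeta\leq\max_\Sigma\phi$. The
sub-mean inequality for $\prod|z-z_l|^\beta$ on disks of radius $1/N$ gives
$\max_\Sigma e^{\beta\phi}\leq CN^2\int e^{\beta\phi}$. Hence the density of $z_1$ is at
most $CN^2e^{-\beta N\zeta}$, and the lemma follows from \textbf{V1} and \textbf{V2}.
\end{proof}

\subsection{Dirichlet form and theta-function}
For a Lipschitz function $\xi$ on $\Sigma$ let $\xi^\Sigma$ be its bounded continuous
extension that is harmonic off $\Sigma$. Set
\begin{equation*}
(\xi,\xi')=\frac{1}{2\pi}\int_\CC\nabla\xi^\Sigma\cdot\nabla\xi'^{\,\Sigma},\qquad
\mm(\xi)=\Bigl(\frac1\beta-\frac14\Bigr)
\Bigl(\frac1{2\pi}\int_\Sigma\Delta\xi-(\xi,\log\rho)\Bigr).
\end{equation*}
The \emph{capacitance matrix} $A=\{(\chi_j,\chi_{j'})\}_{j,j'=1}^{p-1}$ is positive
definite. Since $\sum_{j\leq p}\chi_j=1$ on $\Sigma$, every $\xi$ has a unique
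decomposition
\begin{equation*}
\xi=\xi_0+\sum_{j<p}c_j(\xi)\chi_j,\qquad(\xi_0,\chi_j)=0,\quad j=1,\dots,p,
\end{equation*}
where $c(\xi)=A^{-1}\{(\xi,\chi_j)\}_{j<p}$. By Green's formula, $c(\xi)=0$ means that the
exterior normal derivative of $\xi^\Sigma$ has zero integral over each $\partial\Sigma_j$.
Put
\begin{equation*}
\alpha_N=\{N\mu(\Sigma_j)+\mm(\chi_j)\}_{j<p},\qquad
\Gamma(q)=e^{-\frac\beta2\,q\cdot A^{-1}q},\qquad\Omega=\frac{\sqrt{-1}}{\pi}A^{-1},
\end{equation*}
and define the theta-function with characteristic $\alpha\in\RR^{p-1}$ by
\begin{equation*}
\theta[\alpha](Z\,|\,\Omega)=\sum_{q\in\ZZ^{p-1}+\alpha}
e^{\pi\sqrt{-1}\,(q\cdot\Omega q+2q\cdot Z)}.
\end{equation*}
When $\CC\setminus\Sigma$ is connected, $\Omega$ is the period matrix of the double of the
exterior domain.

We call a real function $h\in C_c^\infty(\Int\Sigma)$ \emph{elementary} if its integral
is $1$ over one component $\Sigma_+$, $-1$ over another component $\Sigma_-$, and $0$ over
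each of the others. Its potential $u=g*h$ is smooth, harmonic off $\Sigma$ and vanishes at
infinity, so that
\begin{equation}\label{pair}
(\xi,u)=\int\xi h,\qquad\beta\,\mm(u)=-\Bigl(1-\frac\beta4\Bigr)\int h\log\rho .
\end{equation}

\begin{lemma}\label{dense}
For given $\Sigma_+$ and $\Sigma_-$ there are elementary functions $h$ for which
$(u_0,u_0)$ is arbitrarily small.
\end{lemma}
\begin{proof}
Consider the Hilbert space of functions, modulo constants, that have finite Dirichlet
integral and are harmonic off $\Sigma$. Let $\mathcal H_0$ be the orthogonal complement of
the $\chi_j^\Sigma$. It contains $g*h'$ for every $h'\in C_c^\infty(\Int\Sigma)$ with zero
integral over each component. An element of $\mathcal H_0$ orthogonal to all such $g*h'$
is constant on each $\Sigma_j$. It is then a linear combination of the $\chi_j^\Sigma$,
hence zero. Thus the functions $g*h'$ are dense in $\mathcal H_0$. Take any elementary $h$
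and replace it by $h-h'$, where $g*h'$ is close to $u_0^\Sigma$.
\end{proof}

\subsection{Gaussian fluctuations and free energy}
We use the following two results.

\begin{theorem}[{\cite[Theorems 1 and 2]{LS}}]\label{clt}
Let $\xi\in\cT$ and $c(\xi)=0$. Then $\cL(\xi)$ converges in law to the Gaussian variable
with mean $\mm(\xi)$ and variance $(\xi,\xi)/\beta$. There is $c>0$ such that, whenever
$t_N\to\infty$ and $t_N=o(N)$, we have $\PP(|\cL(\xi)|\geq t_N)\leq e^{-ct_N^2}$ for large
$N$.
\end{theorem}

Let $h$ be elementary and choose $t_0>0$ so that $\rho_t:=\rho+th\geq\rho/2$ on $\Sigma$
for $|t|\leq t_0$. The potential $V_t=V-2tu$ has equilibrium density $\rho_t$, and it has
the same droplet $\Sigma$ and the same function $\zeta$ as $V$.

\begin{theorem}[{\cite[Theorem 1.1]{BBNY}, \cite[Theorem 2]{Se}}]\label{free}
There are $\kappa\in(0,1)$ and $c_\beta\in\RR$ such that, uniformly in $|t|\leq t_0$,
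\begin{multline*}
\log Z_N(V_t)=-\frac\beta2N^2I(V_t)+\frac\beta4N\log N\\
+N\Bigl(c_\beta-\Bigl(1-\frac\beta4\Bigr)\int_\Sigma\rho_t\log\rho_t\Bigr)+O(N^{1-\kappa}).
\end{multline*}
\end{theorem}

\begin{remark}
The inverse temperature of~\cite{BBNY} is our $\beta/2$, and in~\cite{Se} the expansion is
written in terms of the thermal equilibrium measure. We shall let $t$ depend on $N$, so
the uniformity in $t$ matters. With $\Sigma$ and $\zeta$ fixed, the constants in the
expansion depend on the potential only through a lower bound for the density and bounds
for its derivatives (see the end of Section 2.1 in~\cite{Se}). For $V_t$ these bounds do
not depend on $t$.
\end{remark}

\section{Action functional and partition function}

\subsection{The microscopic scale}
Fix an elementary function $h$ and dilate the plane by the factor $\ell=\sqrt N$. We keep
the notation $z_i,\Sigma,\Sigma_\pm$ for the dilated objects. The functions
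$\rho,\zeta,u$ and all test functions are now evaluated at $z/\ell$, and $h$ stands for
$N^{-1}h(z/\ell)$. The relation $u=g*h$, the formulas~\eqref{pair} and the variables
$\cL(\xi)$ are unchanged. We identify measures with their densities, and a configuration
$X=(z_1,\dots,z_N)$ of distinct points with $\sum\delta_{z_i}$.

We write $\jb z=1+|z|$ and denote by $B(a,R)$ the disk with center $a$ and radius $R$.
The constants implied by $\lesssim$ and $O(\cdot)$ may depend on $\beta,V,h$ and on other
fixed functions. They never depend on $N$, on the index $k$ below, or on positions of
points. The number $N$ is always large.

A \emph{charge} is a compactly supported signed measure of total mass zero. For integers
$|k|\leq t_0N$ introduce the background $\nu_k=\rho\mathbf 1_\Sigma+kh$, of mass $N$. Define
the energy, the \emph{action functional} and the partition function by
\begin{gather*}
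F(f)=\iint_{a\neq b}g(a-b)\,df(a)\,df(b),\\
S_k(X)=\frac\beta2F(X-\nu_k)+\beta N\sum_i\zeta(z_i),\qquad
K_k=\int_{\CC^N}e^{-S_k(X)}dX .
\end{gather*}
Expanding the exponent in~\eqref{gas} around the equilibrium measure, we get
$d\PP=K_0^{-1}e^{-S_0}dX$ and
$Z_N(V_{k/N})=e^{-\beta N^2I(V_{k/N})/2}N^{(\beta/4-1)N}K_k$. Expanding the quadratic form
$F$, we get
\begin{equation}\label{shift}
S_1=S_0-\beta\cL(u)+\frac\beta2(u,u).
\end{equation}
Theorem~\ref{free} and~\eqref{pair} give $\log K_0=N\log N+O(N)$ and
\begin{equation}\label{ratio}
\log\frac{K_k}{K_0}=k\beta\,\mm(u)+O\bigl(k^2/N+N^{1-\kappa}\bigr).
\end{equation}
Since $\int e^{-\beta N\zeta}d^2z\lesssim N$, it also follows that
\begin{equation}\label{tailF}
\PP\bigl(F(X-\nu_0)\geq R\bigr)\leq e^{-\beta R/2+CN}.
\end{equation}
Fix $C_0$ such that $\PP(F(X-\nu_0)>C_0N/2)\leq e^{-N}$, and call $X$
\emph{$k$-regular} if $F(X-\nu_k)\leq C_0N$.

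\subsection{The current}
Take a smooth radial probability density that is positive precisely in the open unit disk,
and let $\eta$ be its dilation to a disk of fixed radius $r\geq5$, to be chosen in
Section 3.1. Put
\begin{equation*}
\eta_x=\eta(\cdot-x),\qquad\sigma_x=\delta_x-\eta_x,\qquad s=g*\sigma_0 .
\end{equation*}
By Newton's theorem $s>0$ for $|z|<r$, $s=0$ for $|z|\geq r$, and $|\nabla s(z)|\leq1/|z|$.

The \emph{current} of a charge $f$ is $J_f(z)=\int(z-w)^{-1}df(w)$. It satisfies
$\bar\partial J_f=\pi f$ and is $O(|z|^{-2})$ at infinity. We say that a function $e$
\emph{dominates} $f$ if
\begin{equation*}
e_f(a):=|f|(B(a,2))+\int_{B(a,2)}|J_f|\lesssim e(a),\qquad a\in\CC .
\end{equation*}
In this case integration by parts gives, for bounded $\xi\in C^1$,
\begin{equation}\label{lin}
|f(\xi)|\lesssim\int e(a)\sup_{B(a,2)}|\nabla\xi|\,d^2a,\qquad f(\xi):=\int\xi\,df .
\end{equation}
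When $X$ and $k$ are given, we always put
\begin{equation*}
f=X-\nu_k,\qquad e(a)=e_f(a)+\jb{a/\ell}^{-2}.
\end{equation*}
In particular, $e\gtrsim1$ within distance $\ell$ of $\Sigma$.

\begin{lemma}\label{energy}
We have $\int e^2+\sum_{i\neq l}s(z_i-z_l)\lesssim F(f)+CN$. Moreover,
$|f(\xi)|\lesssim\|e\|_{2}$ for every $\xi\in\cT\cup\{u\}$.
\end{lemma}
\begin{proof}
This is Onsager's smearing argument. For $f_\eta=X*\eta-\nu_k$ we have
$F(f_\eta)=\frac1{2\pi}\int|J_{f_\eta}|^2$ and
\begin{equation*}
F(f)-F(f_\eta)=\sum_{i\neq l}(s+s*\eta)(z_i-z_l)-N(g*\eta*\eta)(0)-2\sum_i(s*\nu_k)(z_i).
\end{equation*}
The last two terms are $O(N)$. This bounds $\int|J_{f_\eta}|^2$ and
$\sum s(z_i-z_l)$. Since $s\gtrsim1$ on $B(0,4)$, it also bounds $\int X(B(a,2))^2d^2a$.
The inequality $|J_f-J_{f_\eta}|(z)\leq\sum_{|z-z_i|<r}|z-z_i|^{-1}$ completes the proof of
the first statement. The second follows from~\eqref{lin} and
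$|\nabla\xi(z)|\lesssim\ell^{-1}\jb{z/\ell}^{-2}$.
\end{proof}

For a kernel $Q(a,b)$, defined for $a\neq b$, set
\begin{equation*}
[Q]=|Q|+|a-b|\bigl(|\nabla_aQ|+|\nabla_bQ|\bigr)+|a-b|^2|\nabla_a\nabla_bQ|,
\end{equation*}
where all the derivatives are assumed continuous. Fix a smooth function $\gamma$ supported
in the unit disk and equal to $1$ near $0$. Call a positive function \emph{slowly varying}
if it changes by a bounded factor when its arguments move a bounded distance.

\begin{lemma}\label{kernel}
Let $[Q]\lesssim H$, where $H(a,b)$ is bounded and slowly varying, and let $e_1,e_2$
dominate the charges $f_1,f_2$. Then
\begin{multline}\label{parts}
\iint_{a\neq b}Q\,df_1df_2=\iint_{a\neq b}\gamma(a-b)Q\,df_1df_2\\
+\frac1{\pi^2}\iint\bar\partial_a\bar\partial_b\bigl((1-\gamma(a-b))Q\bigr)
J_{f_1}(a)J_{f_2}(b)\,d^2a\,d^2b,
\end{multline}
and
\begin{equation*}
\Bigl|\iint_{a\neq b}Q\,df_1df_2\Bigr|\lesssim
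\iint\frac{H(a,b)}{\jb{a-b}^2}\,e_1(a)e_2(b)\,d^2a\,d^2b .
\end{equation*}
\end{lemma}
\begin{proof}
In the integral of $(1-\gamma)Q$ write $f_j=\bar\partial J_{f_j}/\pi$ and integrate by
parts in each variable. There is no contribution from infinity, since the currents are
$O(|z|^{-2})$. The first kernel on the right of~\eqref{parts} is $O(H)$ and vanishes for
$|a-b|>1$, and the second is $O(H\jb{a-b}^{-2})$. Averaging over disks of radius $2$ gives
the inequality.
\end{proof}

\section{Transfer of a particle}

\subsection{The transformation}
Fix disks $D_\pm$ of equal radius, independent of $N$ before the dilation, such that the
concentric disks of triple radius lie in $\Sigma_\pm$. Let $\eta^{\ell}$ be the dilation of
$\eta$ to the radius of $D_\pm$. Let $W$ and $W^\ell$ be the smooth radial vector fields
with divergences $\eta$ and $\eta^\ell$. Their difference vanishes outside the support of
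$\eta^\ell$.

Let $x\in D_+$ and $y\in D_-$. The function $\eta^\ell(\cdot-x)-\eta^\ell(\cdot-y)-h$ has
zero integral over each component. By the Poincar\'e lemma with compact supports, applied
before the dilation, it is the divergence of a field
$w_0(z)=\ell^{-1}\mathbf w(z/\ell;x/\ell,y/\ell)$. Here $\mathbf w$ is smooth in all
variables, does not depend on $N$, and is supported in a fixed compact subset of the
interior of the droplet. Adding a divergence-free field of the same kind, we arrange that
$w_0(x)=w_0(y)=0$. Put
\begin{gather*}
w=(W-W^\ell)(\cdot-x)-(W-W^\ell)(\cdot-y)+w_0,\\
\nu^t=(1-t)(\nu_k-\eta_y)+t(\nu_{k+1}-\eta_x),\qquad0\leq t\leq1 .
\end{gather*}
Then $\partial_t\nu^t+\dv w=0$. Following J.~Moser~\cite{M}, let $\Phi=\id+v$ be the
time-one map of the field $w/\nu^t$. We choose $r$ so large that $\nu^t\geq\rho/4$ on
$\Sigma$ and that the Lipschitz constant of $v$ is at most $1/10$. This is possible because
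$|D(w/\nu^t)|\leq Cr^{-2}+o(1)$ with $C$ independent of $r$. The diffeomorphism $\Phi$ is the
identity off $\Sigma$, fixes $x$ and $y$, and satisfies
\begin{equation}\label{push}
\Phi_*(\nu_k-\eta_y)=\nu_{k+1}-\eta_x .
\end{equation}

Write $v=v_++v_-$, where $v_-=v\mathbf 1_{\Sigma_-}$, and put
\begin{equation*}
v_+(a)=\bv_+(a-x;\lambda),\quad v_-(a)=\bv_-(a-y;\lambda),\quad
\lambda=(x/\ell,y/\ell,k/N).
\end{equation*}
Regarding $k/N$ as a continuous parameter, we have
\begin{equation}\label{symbol}
|\nabla_z^m\nabla_\lambda^{m'}\bv_\pm(z;\lambda)|\lesssim\jb z^{-1-m},\qquad m+m'\leq2 .
\end{equation}
Indeed, the two corresponding parts of $w/\nu^t$ are supported in $|z|\lesssim\ell$ and
satisfy these bounds by inspection. The trajectories have bounded length, so Gronwall's
inequality carries the bounds over to the flow.

Set $\omega(a)=\jb{a-x}^{-1}+\jb{a-y}^{-1}$. Note that $\omega\gtrsim1/\ell$ on $\Sigma$
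and $\omega(a)\leq\jb{a-b}\,\omega(b)$. Regard vector fields as complex functions and put
\begin{equation*}
q_v(a,b)=\frac{v(a)-v(b)}{a-b}.
\end{equation*}
For every $C^1$ field, differentiation of the quotient gives
\begin{equation}\label{quot}
|a-b||\nabla_aq_v|\lesssim|q_v|+|Dv(a)|,\qquad[q_v]\lesssim|q_v|+|Dv(a)|+|Dv(b)| .
\end{equation}
For our field we have
\begin{equation}\label{qv}
|q_v(a,b)|\lesssim\omega(a)\omega(b).
\end{equation}
To see this for $v_+$, use~\eqref{symbol} with $m=1$ if
$|a-b|\leq\frac12\max(\jb{a-x},\jb{b-x})$, and with $m=0$ otherwise. The field $v_-$ is
treated in the same way.

A \emph{transfer} of $X$ at level $k$ is a pair $(i,x)$ with $y:=z_i\in D_-$ and
$x\in D_+$. Its result is the configuration $X'$ given by
\begin{equation*}
z_i'=x,\qquad z_l'=\Phi(z_l)\quad(l\neq i).
\end{equation*}
We equip the set of transfers of $X$ with the measure $d\varpi=N^{-2}\sum_id^2x$, whose
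total mass is $O(1)$, and disregard the null set where $x$ is a point of $X$. Put
$f^\circ=f-\sigma_y$ and $f'=X'-\nu_{k+1}$. The charge $f^\circ$ is dominated by $e$,
and~\eqref{push} says that
\begin{equation}\label{charges}
f=f^\circ+\sigma_y,\qquad f'=\Phi_*f^\circ+\sigma_x .
\end{equation}
Define $\bU=(U_1,\dots,U_4)$, with $|\bU|=\max|U_j|$, by
\begin{alignat*}{2}
U_1&=\iint_{a\neq b}\log|1+q_v|\,df^\circ df^\circ,&\qquad
U_2&=\int s(a-y)\,df^\circ(a),\\
U_3&=\int s(\Phi(a)-x)\,df^\circ(a),&\qquad U_4&=\sum_{l\neq i}\log\det D\Phi(z_l).
\end{alignat*}
From~\eqref{charges} we get $F(f')-F(f)=-U_1-2U_2+2U_3$. The sum $\sum\zeta(z_l)$ does not
change. For fixed $i$ the map $(X,x)\mapsto(X',y)$ is a bijection of
$\{z_i\in D_-\}\times D_+$ onto $\{z_i'\in D_+\}\times D_-$ with Jacobian $e^{U_4}$. Thus
\begin{equation}\label{cov}
e^{-S_{k+1}(X')}dX'\,d^2y=e^{U}e^{-S_k(X)}dX\,d^2x,\qquad
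U=\frac\beta2U_1+\beta U_2-\beta U_3+U_4 .
\end{equation}

The construction is reversible. The map $(X',y)\mapsto(X,x)$ is the transfer associated
with $-h$, the field $-w$ and the initial background $\nu_{k+1}$. Its vector $\bU$ is
$(-U_1,U_3,U_2,-U_4)$. All estimates below apply to it as well.

\subsection{Typical transfers}
The strain $Dv$ decays like $\omega^2$, which is not integrable. Nevertheless, the cost of
a typical transfer is bounded.

\begin{proposition}\label{tight}
Let $X$ be $k$-regular and $M\geq1$. Outside a set of transfers of $\varpi$-measure
$O(M^{-1/2})$ we have $|\bU|\leq M$ and, for every $\xi\in\cT\cup\{u\}$,
\begin{equation*}
|f'(\xi)-f(\xi)|\lesssim M^{1/2}N^{-3/8}.
\end{equation*}
The constants do not depend on $M$.
\end{proposition}
\begin{proof}
Let $P$ be the convolution of $e^2$ with
$\jb z^{-5/2}+\ell^{-1}\jb z^{-1}\jb{z/\ell}^{-2}$. The function $P$ is slowly varying, and
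$\int P\lesssim N$ by Lemma~\ref{energy}.

We have $U_2=\sum_{l\neq i}s(z_l-z_i)+O(1)$ and
$|U_3|\lesssim1+\sum_{|z_l-x|<2r}(1+|\log|z_l-x||)$. Therefore
\begin{equation}\label{u23}
\int(|U_2|+|U_3|)\,d\varpi\lesssim1 .
\end{equation}
By~\eqref{push}, $\det D\Phi=(\nu_k-\eta_y)/((\nu_{k+1}-\eta_x)\circ\Phi)$ on $\Sigma$.
Hence $|\log\det D\Phi|\lesssim\omega^3+\omega/\ell$ there, and
$|U_4|\lesssim P(x)+P(y)$.

To estimate $U_1$, write $\log|1+q_v|=\re q_v+Q_2$. The remainder $Q_2$ is a smooth
function of $q_v$ vanishing to second order at $0$. By~\eqref{quot} and~\eqref{qv},
$[Q_2]\lesssim\omega(a)^3\omega(b)+\omega(a)\omega(b)^3$. The kernel
\begin{equation*}
\omega(a)^{7/4}\omega(b)^{-1/4}\jb{a-b}^{-2}\leq\omega(a)^{3/2}\jb{a-b}^{-7/4}
\end{equation*}
is bounded in $L^2(\CC^2)$. Lemma~\ref{kernel} and the Cauchy--Schwarz inequality show that
$Q_2$ contributes $O(\int\omega^{5/2}e^2)=O(P(x)+P(y))$ to $U_1$.

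For the linear term we use~\eqref{parts} and the identity
\begin{equation*}
\bar\partial_a\bar\partial_b\,q_v(a,b)=0,\qquad a\neq b .
\end{equation*}
It shows that both integrals on the right of~\eqref{parts} extend only over $|a-b|\leq1$.
The charge $\sigma_y$ and its current vanish outside $B(y,r)$, so replacing $f^\circ$ by
$f$ produces an error $O(P(y))$. Replacing $v$ in both kernels by its first-order Taylor
polynomial at $a$ produces an error $O(\int\omega^3e^2)$. What remains is linear in
$Dv(a)$. Thus
\begin{equation*}
U_1=\int Dv\cdot dT+O(P(x)+P(y)),\qquad|T|(B(a,1))\lesssim e(a)^2,
\end{equation*}
where the matrix-valued measure $T$ depends on $f$ but not on the transfer. The variational
equation of the flow gives, on $\Sigma$,
\begin{equation*}
Dv(a)=\frac{\mathbf 1_{\Sigma_+}(a)DW(a-x)-\mathbf 1_{\Sigma_-}(a)DW(a-y)}{\nu_k(a)}
+O\bigl(\omega(a)^3+\omega(a)/\ell\bigr).
\end{equation*}
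Put $R_\pm(z)=\int_{\Sigma_\pm}\nu_k(a)^{-1}DW(a-z)\cdot dT(a)$ and $P^*=P+|R_+|+|R_-|$. We
have proved that
\begin{equation*}
|U_1|+|U_4|\lesssim P^*(x)+P^*(y).
\end{equation*}

Since $DW=\nabla^2\Delta^{-1}\eta$, the functions $R_\pm$ are sums of second-order Riesz
transforms of functions with $L^1$ norm $O(N)$. By the Calder\'on--Zygmund weak type
$(1,1)$ inequality~\cite[Chapter II]{St}, the set $\{P^*>t\}$ has area $O(N/t)$. The bound
$|D^2W(z)|\lesssim\jb z^{-3}$ gives $|\nabla R_\pm|\lesssim P$, so $P^*$ is slowly varying.
The number of particles in $\{P^*>t\}$ is therefore
\begin{equation*}
\lesssim\int_{\{P^*>t/C\}}e\lesssim Nt^{-1/2}.
\end{equation*}
Take $t=M/C$ with $C$ large and use~\eqref{u23}. Outside a set of measure $O(M^{-1/2})$ we
get $|\bU|\leq M$ and $P(x)+P(y)\leq M$.

Finally, $f'(\xi)-f(\xi)=f^\circ(\xi\circ\Phi-\xi)+O(1/\ell)$ by~\eqref{charges}, and
$|\nabla(\xi\circ\Phi-\xi)|\lesssim\ell^{-1}\omega^2\mathbf 1_\Sigma$. By~\eqref{lin},
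\begin{equation*}
|f^\circ(\xi\circ\Phi-\xi)|\lesssim\frac1\ell\Bigl(\int\omega^{5/2}e^2\Bigr)^{1/2}
\Bigl(\int_{|a|\leq C\ell}\omega^{3/2}\Bigr)^{1/2}\lesssim M^{1/2}\ell^{-3/4}.\qedhere
\end{equation*}
\end{proof}

\subsection{Two successive transfers}
Fix nonzero test functions $0\leq\varphi_\pm\leq1$ with compact supports in the open disks
$D_\pm$, and put $\Lambda=\int\varphi_+d\nu_0\int\varphi_-d^2z$. This number is of order
$N^2$. Fix $M\geq1$; from now on the constants may depend on $M$. Let $\psi(\bU)$ be a
Lipschitz function such that $0\leq\psi\leq e^U$, $\psi=e^U$ for $|\bU|\leq M$, and $\psi=0$
for $|\bU|\geq M+1$. Define the \emph{mean weight} of the transfers of $X$ at level $k$ by
\begin{equation*}
Y_k(X)=\frac1\Lambda\sum_i\int\varphi_+(x)\varphi_-(z_i)\,\psi(\bU)\,d^2x .
\end{equation*}
Clearly $Y_k\lesssim1$ for all $X$.

\begin{proposition}\label{stable}
Let $X$ be $k$-regular, and let $\tilde X$ denote the result of its transfer
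$(\tilde\imath,\tilde x)$. Then
\begin{equation*}
\int_{\{\psi\neq0\}}|Y_{k+1}(\tilde X)-Y_k(X)|\,d\varpi(\tilde\imath,\tilde x)
\lesssim\frac{\log^3N}{N}.
\end{equation*}
\end{proposition}
\begin{proof}
Let $\tilde y=z_{\tilde\imath}$, and let $\Psi=\id+\tilde v$ and $\tilde\omega$ be the map and
the function $\omega$ belonging to $(\tilde\imath,\tilde x)$. For $i\neq\tilde\imath$ we compare
the transfer $(i,x)$ of $X$, with data $y,v,\omega,\bU$, and the transfer $(i,\Psi(x))$ of
$\tilde X$ at level $k+1$. Denote the map of the latter by $\id+v^1$ and its vector by
$\hat\bU$, and put $\hat v=v^1\circ\Psi$. Because of the factors $\varphi_\pm$, only points
$x,y$ far from $\partial D_\pm$ matter, so both transfers are defined. Set
\begin{gather*}
\vartheta(a)=\tilde\omega(a)^2+\tilde\omega(x)^2+\tilde\omega(y)^2,\qquad
H(a,b)=(\omega(a)^2+\omega(b)^2)(\vartheta(a)+\vartheta(b)),\\
\cE=\iint\frac{H(a,b)}{\jb{a-b}^2}\,e(a)e(b)\,d^2a\,d^2b .
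\end{gather*}
Note that $1/N\lesssim\vartheta\lesssim1$. We claim that
\begin{equation}\label{claim}
\min(1,|\hat\bU-\bU|)\lesssim\cE .
\end{equation}

First we compare the kernels. We have $\Psi(a)-\Psi(x)=(a-x)(1+q_{\tilde v}(a,x))$, where
$|q_{\tilde v}(a,x)|\leq\min(1/10,C\vartheta(a))$. The parameters $\lambda$ of the two
transfers differ by $O(\tilde\omega(x)^2+\tilde\omega(y)^2)$. Hence~\eqref{symbol} gives
\begin{equation*}
|\hat v_+-v_+|(a)\lesssim\frac{\vartheta(a)}{\jb{a-x}},\qquad
|D\hat v_+-Dv_+|(a)\lesssim\frac{\vartheta(a)}{\jb{a-x}^2},
\end{equation*}
and similarly for $v_-$. It follows that $|q_{\hat v_+-v_+}|\lesssim H$. If
$|a-b|>\frac12\max(\jb{a-x},\jb{b-x})$, this is a consequence of the first bound. Otherwise
we integrate the second bound along one of three arcs from $a$ to $b$: the segment or one of
the two semicircles. These arcs meet only at their ends, at nonzero angles. So for every
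point $z$ at least two of them stay at distance $\gtrsim\min(|z-a|,|z-b|)$ from $z$. One
arc therefore has this property for both $\tilde x$ and $\tilde y$, and
$\vartheta\lesssim\vartheta(a)+\vartheta(b)$ along it. The same argument applies to $v_-$,
and~\eqref{quot} gives $[q_{\hat v}-q_v]\lesssim H$.

The kernel of $U_1$ is $Q=\log|1+q_v|$. The kernel of $\hat U_1$, pulled back by $\Psi$, is
$\hat Q=\log|1+\hat q|$, where $\hat q=q_{\hat v}/(1+q_{\tilde v})$ has modulus at most $1/10$.
By the Leibniz and chain rules,
\begin{equation}\label{kernels}
[\hat Q-Q]\lesssim[q_{\hat v}-q_v]+[q_v][q_{\tilde v}]\lesssim H,\qquad
[\hat Q]\lesssim\omega(a)^2+\omega(b)^2 .
\end{equation}

Next we compare the charges. By~\eqref{charges}, the pull-back by $\Psi$ of
$\tilde X-\nu_{k+1}-\sigma_{\Psi(y)}$ is $f^\circ+\varrho$, where
\begin{equation*}
\varrho=-\sigma_{\tilde y}+\Psi^{-1}_*\sigma_{\tilde x}
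+\bigl(\Psi^{-1}_*\eta_{\Psi(y)}-\eta_y\bigr).
\end{equation*}
The three terms are charges supported within distance $2r$ of $\tilde y$, $\tilde x$ and $y$.
The first two have bounded variation, and the third has density $O(\tilde\omega(y)^2)$.
Hence $\varrho$ is dominated by
\begin{equation*}
\tilde\omega(a)^2+\tilde\omega(y)^2\jb{a-y}^{-2}\lesssim\vartheta(a)e(a).
\end{equation*}
Now Lemma~\ref{kernel} and~\eqref{kernels} give $|\hat U_1-U_1|\lesssim\cE$.

For the other components, note that $e\gtrsim1$ near $\Sigma$. The part of $\cE$ with
$|a-b|\leq1$ therefore shows that
\begin{equation}\label{lower}
\sum_{z_l\in\Sigma}\omega(z_l)^2\vartheta(z_l)+\vartheta(x)+\vartheta(y)
+\omega(\tilde x)^2+\omega(\tilde y)^2\lesssim\cE .
\end{equation}
Since $|Dv^1\circ\Psi-Dv|\lesssim\omega^2\vartheta$, the left side bounds $|\hat U_4-U_4|$.
If $|x-\tilde x|\leq10r$ or $|y-\tilde y|\leq10r$, then $\cE\gtrsim1$ and~\eqref{claim} is
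trivial. Otherwise only the third term of $\varrho$ enters $\hat U_2$, where it contributes
$O(\vartheta(y))$, and no term of $\varrho$ enters $\hat U_3$. The arguments of $s$ in $U_2$
and $\hat U_2$ are $a-y$ and $(a-y)(1+q_{\tilde v}(a,y))$. In $U_3$ and $\hat U_3$ they are
$(a-x)(1+q_v(a,x))$ and $(a-x)(1+q_{\tilde v}(a,x)+q_{\hat v}(a,x))$. As
$|\nabla s(z)|\leq1/|z|$, the integrands differ by $O(\vartheta)$ on $B(y,2r)$ and
$B(x,2r)$ respectively, and they vanish elsewhere. By~\eqref{lower}, this
proves~\eqref{claim}.

We now substitute $\Psi(x)$ for the integration variable in $Y_{k+1}(\tilde X)$. We have
\begin{equation*}
\varphi_+(\Psi(x))\varphi_-(\Psi(y))\det D\Psi(x)-\varphi_+(x)\varphi_-(y)
=O(\vartheta(x))=O(\cE),
\end{equation*}
and the terms with $i=\tilde\imath$ are $O(1/N)$. If $\psi(\bU)\neq0$ or $\psi(\hat\bU)\neq0$,
then $U_2$ or $\hat U_2$ is at most $M+1$. Since $s\gtrsim1$ on $B(0,2)$, in both cases $i$
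belongs to the set $\mathcal I=\{i:X(B(z_i,1))\leq C\}$, for a suitable $C$. The same is
true of $\tilde\imath$. The integral in the proposition is therefore
\begin{equation*}
\lesssim\frac1N+\iint_{i,\tilde\imath\in\mathcal I}\cE\,d\varpi(i,x)\,d\varpi(\tilde\imath,\tilde x).
\end{equation*}
Every unit disk contains $O(1)$ points $z_i$ with $i\in\mathcal I$, so
\begin{equation*}
\int_{i\in\mathcal I}\omega(a)^2\,d\varpi(i,x)\lesssim\frac{\log N}{N+|a|^2},
\end{equation*}
and the same holds for $\tilde\omega$. Integrating first over $(\tilde\imath,\tilde x)$ and then
over $(i,x)$, we bound the double integral by a constant times
\begin{equation*}
\frac{\log^2N}{N}\iint\frac{e(a)e(b)}{(N+|a|^2)\jb{a-b}^2}\,d^2a\,d^2b .
\end{equation*}
In the last integral the region $|a-b|\leq\ell$ contributes $O(N^{-1}\|e\|_2^2\log N)$ by
Young's inequality. Its complement contributes $O(N^{-1}\|e\|_2^2)$ by the Cauchy--Schwarz
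inequality, applied in $b$ and then in $a$. Since $\|e\|_2^2\lesssim N$, the proof is
complete.
\end{proof}

\section{Ward identities and the tau-function}

We start by comparing the mean weight with the free energy. By Lemma~\ref{energy}, if $X$
is $k$-regular and $k=o(N)$, then
\begin{equation}\label{norm}
\frac1\Lambda\sum_i\varphi_+(z_i)\int\varphi_-(y)\,d^2y=1+o(1).
\end{equation}

\begin{proposition}\label{chem}
For every $M\geq1$ and every $\Upsilon>e^{\beta\mm(u)}$ we have
$\PP(Y_0\geq\Upsilon)\to0$.
\end{proposition}
\begin{proof}
Let $\delta=\kappa/3$ and $k_*=\lfloor N^{1-2\delta}\rfloor$. For $0\leq k\leq k_*$ let
$\mathcal G_k$ be the set of configurations satisfying
\begin{equation*}
F(X-\nu_k)\leq C_0N/2+5k(M+1),\qquad Y_k(X)\geq\Upsilon-kN^{\delta-1}.
\end{equation*}
They are $k$-regular. Let $X\in\mathcal G_k$ with $k<k_*$. A transfer with $\psi\neq0$
changes the energy by at most $5(M+1)$. By Proposition~\ref{stable} and Markov's
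inequality, the transfers with $\psi\neq0$ and $X'\notin\mathcal G_{k+1}$ have measure
$O(N^{-\delta}\log^3N)$. Since $\psi$ is bounded and $\psi\leq e^U$, we get
\begin{equation*}
\frac1\Lambda\sum_i\int\varphi_+(x)\varphi_-(z_i)\,e^U\,
\mathbf 1_{\mathcal G_{k+1}}(X')\,d^2x\geq\Upsilon-o(1),
\end{equation*}
uniformly in $k$ and $X$. Multiply by $e^{-S_k}$, integrate over $\mathcal G_k$, and
use~\eqref{cov} and~\eqref{norm}. This gives
\begin{equation*}
\int_{\mathcal G_{k+1}}e^{-S_{k+1}}\geq(\Upsilon-o(1))\int_{\mathcal G_k}e^{-S_k}.
\end{equation*}
Iterating and using~\eqref{ratio}, we obtain
\begin{equation*}
(\Upsilon-o(1))^{k_*}\,\PP(\mathcal G_0)\leq\frac{K_{k_*}}{K_0}=e^{k_*(\beta\mm(u)+o(1))}.
\end{equation*}
Hence $\PP(\mathcal G_0)\to0$. Finally,
$\PP(Y_0\geq\Upsilon)\leq\PP(\mathcal G_0)+e^{-N}$.
\end{proof}

Next we apply a single transfer to the Gibbs measure. Let $\xi_1=u$ and
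$\xi_2,\dots,\xi_m\in\cT$, and put
\begin{equation*}
\bL=(\cL(\xi_1),\dots,\cL(\xi_m)),\qquad\bh=((\xi_1,u),\dots,(\xi_m,u)).
\end{equation*}
Suppose that $F(X'-\nu_0)\leq C_0N/2$. Then $X'$ is $1$-regular, by~\eqref{shift} and
Lemma~\ref{energy}. Give its inverse transfers $(i,y)$, from level $1$ to level $0$, the
weight $\Lambda^{-1}\varphi_+(z_i')\varphi_-(y)\,d^2y$. By~\eqref{norm}, those that satisfy
the conclusion of Proposition~\ref{tight} have total weight at least
$1-\varepsilon_M-o(1)$, where $\varepsilon_M\to0$ as $M\to\infty$. For each of them the
resulting configuration $X$ and its transfer back to $X'$ satisfy $\psi(\bU)=e^U$ and
$|\bL(X')-\bL(X)-\bh|<N^{-1/4}$. By~\eqref{shift} they also satisfy
\begin{equation*}
S_0(X')=S_1(X')+\beta\cL(u)(X)+\frac\beta2(u,u)+o(1).
\end{equation*}
For a Borel function $G\geq0$ on $\RR^m$ let $G_N(t)$ be the supremum of $G$ over the open
ball with center $t$ and radius $N^{-1/4}$. The change of variables~\eqref{cov} now gives
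\begin{multline}\label{basic}
(1-\varepsilon_M-o(1))\,\EE\bigl[G(\bL);\,F(X-\nu_0)\leq C_0N/2\bigr]\\
\leq\EE\bigl[G_N(\bL+\bh)\,e^{-\beta\cL(u)-\frac\beta2(u,u)}\,Y_0\bigr],
\end{multline}
where $o(1)$ does not depend on $G$.

Let $G$ be continuous with compact support. Then $G_N\to G$ uniformly, and both $Y_0$ and
$G_N(\bL+\bh)e^{-\beta\cL(u)}$ are bounded. Apply Proposition~\ref{chem}, and then let
$\Upsilon\downarrow e^{\beta\mm(u)}$ and $M\to\infty$. We obtain
\begin{equation*}
\EE\,G(\bL)\leq\EE\,G^\sharp(\bL)+o(1),\qquad
G^\sharp(t)=G(t+\bh)\,e^{-\beta(t_1-\mm(u))-\frac\beta2(u,u)} .
\end{equation*}
The function $-h$ is also elementary, and the corresponding operation takes $G^\sharp$ back
to $G$. Therefore the opposite inequality holds too. We have proved the following
statement.

\begin{theorem}[Ward identity]\label{ward}
For every elementary $h$ and every $G\in C_c(\RR^m)$,
\begin{equation*}
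\EE\,G(\bL)=\EE\Bigl[G(\bL+\bh)\,e^{-\beta(\cL(u)-\mm(u))-\frac\beta2(u,u)}\Bigr]+o(1).
\end{equation*}
\end{theorem}

\begin{remark}
For a free field this is the formula for a shift by the potential of a source, which is
used in~\cite[Part 2]{T}. Here the source must have integral charges on the components.
This is the sense in which the boson is compactified.
\end{remark}

Inequality~\eqref{basic} also gives the tightness needed to pass to the limit.

\begin{lemma}\label{tails}
For every $\xi\in\cT$ there are $C,c>0$ such that
$\PP(|\cL(\xi)|\geq t)\leq Ce^{-ct^2}$ for all $t\geq0$ and all large $N$.
\end{lemma}
\begin{proof}
For $t\geq C_1\sqrt N$, with $C_1$ large, this follows from Lemma~\ref{energy}
and~\eqref{tailF}. Let $t\leq C_1\sqrt N$. If $c(\xi)=0$, the bound follows from
Theorem~\ref{clt}, since otherwise it would fail along a sequence $t_N\to\infty$.

In~\eqref{basic} fix $M$ with $\varepsilon_M<1/2$ and let $G$ be the indicator function of
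$\{t_1\geq t+(u,u)+1\}$. We get
\begin{equation*}
\PP\bigl(\cL(u)\geq t+(u,u)+1\bigr)\leq Ce^{-\beta t}\,\PP(\cL(u)\geq t)+e^{-N}.
\end{equation*}
Iteration gives $\PP(\cL(u)\geq t)\leq Ce^{-ct^2}+Ce^{-N}$, and the same holds for $-u$. By
Lemma~\ref{loc}, the required bound holds for every test function that equals $u$ near
$\Sigma$. Choose such functions $u^{(j)}$, $j<p$, with $\Sigma_+=\Sigma_j$ and
$\Sigma_-=\Sigma_p$. By~\eqref{pair}, the function $\xi-\sum_{j<p}(\xi,\chi_j)u^{(j)}$ is
orthogonal to all $\chi_j$, and the general case follows.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $\beta>0$, let $V$ satisfy \textbf{V1--V3}, and let $\xi\in\cT$. Let $\mathfrak n_N$ be
the random vector that takes the value $n\in\ZZ^{p-1}$ with probability proportional to
$\Gamma(n-\alpha_N)$. Let $\mathcal Z$ be an independent centered Gaussian variable of
variance $(\xi_0,\xi_0)/\beta$. As $N\to\infty$, the following statements hold.
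\begin{itemize}
\item[(i)] The total variation distance between the laws of $n=(n_1,\dots,n_{p-1})$ and
$\mathfrak n_N$ tends to $0$.
\item[(ii)] For every bounded continuous function $G$,
\begin{equation*}
\EE\,G\bigl(n-\alpha_N,\cL(\xi)\bigr)-\EE\,G\bigl(\mathfrak n_N-\alpha_N,\,
\mm(\xi)+\mathcal Z+c(\xi)\cdot(\mathfrak n_N-\alpha_N)\bigr)\to0 .
\end{equation*}
\item[(iii)] The $\tau$-function $\tau_N(\xi)=\EE\,e^{\cL(\xi)}$ satisfies~\eqref{tau}.
\end{itemize}
\end{theorem}
\begin{proof}
By Lemma~\ref{loc}, $n-\alpha_N=\{\cL(\chi_j)-\mm(\chi_j)\}_{j<p}$ with probability tending
to $1$. By Lemma~\ref{tails}, it suffices to argue along a subsequence on which
$\alpha_N\to\alpha$ modulo $\ZZ^{p-1}$ and $(n-\alpha_N,\cL(\xi_0)-\mm(\xi_0))$ converges in
law to a pair $(q,\mathcal Z)$. Then $q\in\ZZ^{p-1}-\alpha$, and $\mathcal Z$ has the required
law by Theorem~\ref{clt}.

Let $h$ be elementary with $\Sigma_+=\Sigma_j$ and $\Sigma_-=\Sigma_p$, and let $d$ be the
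$j$-th basis vector. By~\eqref{pair} we have $c(u)=A^{-1}d$ and
$(u,u)=(u_0,u_0)+d\cdot A^{-1}d$. Along a further subsequence $\cL(u)-\mm(u)$ converges,
jointly with the above pair, to $\mathcal Z'+q\cdot A^{-1}d$. Here $\mathcal Z'$ is a centered
Gaussian variable of variance $(u_0,u_0)/\beta$, by Theorem~\ref{clt} and Lemma~\ref{loc}.
Pass to the limit in Theorem~\ref{ward}, and remove the cutoff in the variable $\cL(u)$ by
monotone convergence. For non-negative $G\in C_c(\RR^{p})$ we obtain
\begin{equation*}
\EE\,G(q,\mathcal Z)=\EE\Bigl[G\bigl(q+d,\mathcal Z+(\xi_0,u_0)\bigr)
\frac{\Gamma(q+d)}{\Gamma(q)}\,e^{-\beta\mathcal Z'-\frac\beta2(u_0,u_0)}\Bigr].
\end{equation*}
The law of $(q,\mathcal Z)$ does not depend on $h$. By Lemma~\ref{dense} we may let
$(u_0,u_0)\to0$. Then $(\xi_0,u_0)\to0$ and the last factor tends to $1$ in $L^1$, so
\begin{equation*}
\EE\,G(q,\mathcal Z)=\EE\Bigl[G(q+d,\mathcal Z)\frac{\Gamma(q+d)}{\Gamma(q)}\Bigr].
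\end{equation*}
This says that the measure $\Gamma(q_0)^{-1}\PP(q=q_0,\,\mathcal Z\in\cdot\,)$ is unchanged when
$q_0$ is shifted by a basis vector. Hence it does not depend on $q_0$. Thus $q$ and
$\mathcal Z$ are independent, and the law of $q$ is proportional to $\Gamma$. This is also the
limit law of $\mathfrak n_N-\alpha_N$, which proves (i). Statement (ii) follows from the
identity
\begin{equation*}
\cL(\xi)=\mm(\xi)+\bigl(\cL(\xi_0)-\mm(\xi_0)\bigr)
+\sum_{j<p}c_j(\xi)\bigl(\cL(\chi_j)-\mm(\chi_j)\bigr).
\end{equation*}
By Lemma~\ref{tails} the variables $e^{\cL(\xi)}$ are uniformly integrable. The quotient of
theta-functions in~\eqref{tau} equals $\EE\,e^{c(\xi)\cdot(\mathfrak n_N-\alpha_N)}$, so (iii)
follows from (ii).
\end{proof}

\begin{corollary}
The statistic $\cL(\xi)$ has a Gaussian limit along some subsequence if and only if
$c(\xi)=0$. For all $\xi,\xi'\in\cT$,
\begin{multline*}
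\Cov(\cL(\xi),\cL(\xi'))=\frac{(\xi_0,\xi_0')}{\beta}\\
-\frac1{4\pi^2}\sum_{j,j'<p}c_j(\xi)c_{j'}(\xi')
\frac{\partial^2\log\theta[-\alpha_N](Z\,|\,\frac\beta2\Omega)}{\partial Z_j\partial Z_{j'}}
\bigg|_{Z=0}+o(1).
\end{multline*}
\end{corollary}
\begin{proof}
If $c(\xi)=0$, apply Theorem~\ref{clt}. If $c(\xi)\neq0$, every limit has a non-constant
discrete independent summand, so it is not Gaussian by Cram\'er's theorem. The formula
follows from Theorem~\ref{main}, Lemma~\ref{tails} and polarization.
\end{proof}

\begin{remark}
Thus the conditions imposed on $\xi$ in~\cite{LS} are necessary as well as sufficient. The
covariance formula is the counterpart of the two-point current correlation function
in~\cite[Part 1]{T}, which is the sum of the bidifferential with zero $a$-periods and a
second logarithmic derivative of the theta-function.
\end{remark}

\begin{remark}
Let $V$ be radial, and let $\Sigma$ consist of an inner component $\Sigma_1$ and an outer
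component, separated by the gap $r_1<|z|<r_2$. Then $A^{-1}=\log(r_2/r_1)$, and the
asymptotic law of $n_1$ is proportional to
\begin{equation*}
\Bigl(\frac{r_1}{r_2}\Bigr)^{\frac\beta2(n_1-N\mu(\Sigma_1))^2}
\Bigl(\frac{\rho(r_2)}{\rho(r_1)}\Bigr)^{(1-\frac\beta4)n_1}.
\end{equation*}
For $\beta=2$ this is the discrete normal law found in~\cite{ACC,AC}.
\end{remark}

\begin{remark}
The estimates of Section 3 use nothing about a configuration except a bound on its total
energy. This is why no decay of correlations is needed, and why the result is insensitive
to a possible phase transition in $\beta$. The argument gives no rate of convergence, and we
have not considered droplets with singular boundary points.
\end{remark}

\end{document}
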